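\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fM}{\mathfrak M}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\CC}{CC}
\DeclareMathOperator{\CF}{CF}
\DeclareMathOperator{\Lag}{Lag}
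\DeclareMathOperator{\Eu}{Eu}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Filt}{Filt}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

\title{The microlocal index formula for Artin stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Maulik and Treumann extended Kashiwara's index formula from manifolds to orbifolds, and deduced Behrend's formula for projective Deligne--Mumford stacks. We prove an index formula for complex Artin stacks with a proper good moduli space. The stack may be singular, need not embed in a smooth stack, and may have stabilizers of positive dimension. The Lagrangian cycles need not be conic. We obtain Behrend's formula for all proper Deligne--Mumford stacks. We also prove that generalized Donaldson--Thomas invariants, including those of strictly semistable Bridgeland objects, are degrees of deformation invariant virtual classes.
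\end{abstract}

\maketitle

\section{Introduction}

\subsection{Known results}
Kashiwara's index formula \cite{K} says that the Euler integral of a constructible function $f$ on a compact manifold is the intersection number of its characteristic cycle $\CC(f)$ with the zero section $\zeta$. Maulik and Treumann \cite{MT} proved it for smooth real analytic orbifolds:
\begin{equation}\label{eq:MT}
\deg(\CC(f)\cdot\zeta)=\int_X \frac{f(x)}{|G_x|}\,d\chi ,
\end{equation}
where $G_x$ is the stabilizer of $x$. They deduced Behrend's formula $\deg[X]^{\rm vir}=\int_X\nu_X/|G_x|\,d\chi$ for \emph{projective} Deligne--Mumford (DM) stacks with a symmetric obstruction theory. Behrend had asked for it on all proper DM stacks \cite[Remark 4.19]{Be}.

Jiang \cite{Ji1} later constructed Chern--Schwartz--MacPherson classes on DM stacks with quasi-projective coarse space. He also treated semi-perfect obstruction theories \cite{Ji2}, again using a projective embedding. Ohmoto \cite{Oh} constructed such classes on quotient Artin stacks. They are functorial for representable proper maps, which excludes the map to a point.

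For stabilizers of positive dimension, Euler integrals were defined by Joyce and Song \cite{JS} for moduli of objects, and by Bu, Ib\'a\~nez N\'u\~nez and Kinjo \cite{BIK} for general stacks. Joyce and Song proved that the resulting generalized Donaldson--Thomas (DT) invariants of semistable \emph{sheaves} are deformation invariant, using auxiliary moduli of pairs. For Bridgeland semistable objects the invariants were defined in \cite{PT}. Their deformation invariance is proved in \cite[\S28]{BLMNPS} when there are no strictly semistable objects. Different deformation invariant numbers are constructed by Kirwan blow-ups in \cite{KLS,Sa}.

\subsection{New results}
We work with complex algebraic stacks and algebraically constructible functions, which is the setting of Behrend's question. We do not treat the real subanalytic functions that \cite{MT} also allows.

In \S\ref{sec:lag} we define the group $\Lag(X)$ of Lagrangian cycles on any stack $X$. A cycle $\Lambda$ has a constructible function $\nu_\Lambda$, its local intersection multiplicity with the zero section, and $\nu_{\CC(f)}=f$. In \S\ref{sec:DM} we define a Gysin map $0^!:\Lag(X)\to A_0(X)$ for every separated DM stack.

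For Artin stacks, the factor $1/|G_x|$ in \eqref{eq:MT} is replaced by a \emph{balanced weight} $w$. This is an explicit constructible function built from the filtrations of a point (Definition \ref{def:weight}).

\begin{mainthm}\label{A}
Let $X$ be an Artin stack of finite type over $\C$ with affine diagonal and a separated good moduli space $p:X\to M$. Let $w$ be a balanced weight, and put $p^w_*f(m)=\int_{p^{-1}(m)}fw\,d\chi$. There is a unique linear map $p_*:\Lag(X)\to\Lag(M)$ such that
\begin{equation}\label{eq:char}
\nu_{p_*\Lambda-du}=p^w_*\,\nu_{\Lambda-du}
\end{equation}
for all \'etale-local regular functions $u$ on $M$. The intersection class $\Lambda\cdot\zeta:=0^!p_*\Lambda\in A_0(M)$ has the following properties.
\begin{enumerate}
\item \emph{Index formula.} If $M$ is proper, then $\deg(\Lambda\cdot\zeta)=\int_X\nu_\Lambda w\,d\chi$. In particular, for every constructible function $f$,
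\[
\deg(\CC(f)\cdot\zeta)=\int_X f\,w\,d\chi .
\]
\item \emph{Conservation of number.} Suppose $X$ maps to a smooth connected curve $B$, and $\Lambda_b\in\Lag(X_b)$ is a family. Then the classes $\Lambda_b\cdot\zeta\in A_0(M_b)$ are the fibres of one class in $A_1(M)$. If $M\to B$ is proper, their degree is constant.
\item If $X$ is a separated DM stack, then $w(x)=1/|G_x|$ and $\Lambda\cdot\zeta=p_*0^!\Lambda$. If $X$ is also smooth, then $0^!$ is the usual Gysin map of $T^*X$, so that (1) recovers \eqref{eq:MT}.
\end{enumerate}
\end{mainthm}

The map $p_*$ is constructed by intersection theory on cotangent bundles of local GIT quotients.

\begin{mainthm}\label{B}
Let $p:X\to M$ be as above.
\begin{enumerate}
\item A balanced weight exists if the connected components of $\Map(B\Gm,X)$ are quasi-compact. This holds for all quotient stacks $[Y/GL_n]$ and all DM stacks.
\item Let $X$ be the $\Gm$-rigidification of a stack $\fM$ of Gieseker or Bridgeland semistable objects of a fixed class, on a smooth projective variety or a family of these. Then $X$ has a canonical balanced weight $w^{\rm JS}$. On a Calabi--Yau threefold, $\int_X\nu_Xw^{\rm JS}d\chi$ is the generalized DT invariant of \cite{JS,PT}.
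\end{enumerate}
\end{mainthm}

Here $\nu_X$ is the Behrend function. Its pullback to a smooth chart $U\to X$ is $(-1)^{\dim(U/X)}\nu_U$.

\begin{mainthm}\label{C}
\leavevmode
\begin{enumerate}
\item Let $X$ be a separated DM stack with a symmetric obstruction theory. Then $[X]^{\rm vir}=0^!\CC(\nu_X)$. Hence Behrend's formula holds for every proper $X$.
\item Let $X,M,w$ be as in Theorem \ref{A}, over a smooth connected curve $B$. Suppose that $X$, or a $\Gm$-gerbe over $X$, is the truncation of a derived Artin stack with a $(-1)$-shifted symplectic form relative to $B$. Then the classes
\[
[X_b]^{\rm vir}_w:=\CC(\nu_{X_b})\cdot\zeta\in A_0(M_b)
\]
are the fibres of one class in $A_1(M)$. If $M\to B$ is proper, then $\deg[X_b]^{\rm vir}_w=\int_{X_b}\nu_{X_b}w\,d\chi$ is independent of $b$.
\end{enumerate}
\end{mainthm}

\begin{maincor}\label{D}
Consider a smooth projective family of Calabi--Yau threefolds over $B$, with a stability condition over $B$ in the sense of \cite{BLMNPS}. The generalized DT invariant of the semistable objects of any fixed class is independent of $b\in B$, whether or not there are strictly semistable objects.
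\end{maincor}

To our knowledge, these results are new for Artin stacks, and in the DM case they remove the projectivity hypotheses used in \cite{Be,MT,Ji1,Ji2}.

The weight cannot simply be $1/|G_x|$ wherever $G_x$ is finite. Let $\Gm$ act on $\C^2$ with weights $(1,-1)$, and consider the critical scheme of $(xy)^2-bxy$. Its Behrend function is $1$ at the origin and $-1$ on each free orbit. There is one free orbit for $b\ne0$, and there are two for $b=0$. Deformation invariance forces the weights of the two punctured axes to add up to $1$.

\subsection{Sources of ideas}
Section \ref{sec:DM} combines MacPherson's graph construction \cite{Mac} with the cycles on sheaves of Chang and Li \cite{CL}. Balanced weights are an orbifold variant of the $\epsilon$-motives of \cite{Jo,BIK}. The valuations in \S\ref{sec:weights} correspond to the Zie and Dynkin elements of Aguiar and Mahajan \cite{AM}. The two-parameter degeneration in \S\ref{sec:DT} is modelled on Vistoli's rational equivalence \cite{Vi}. The main new step is Proposition \ref{prop:key}, which expresses the local Euler integral of an Artin stack through proper pushforwards from orbifolds.

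\subsection{Conventions}
Stacks have affine diagonal and, except for mapping stacks, are of finite type over $\C$. Curves are smooth and connected. Cycles, Chow groups and the groups $\CF(X)$ of constructible functions have rational coefficients. The integral $\int d\chi$ is taken over isomorphism classes of points and ignores stabilizers. It satisfies Fubini's theorem, and fibre integrals are constructible \cite{Jo2}. For a morphism $h$ of DM type, $h_*f(y)$ is the integral of $f/|\Aut|$ over the fibre stack at $y$. This pushforward is functorial. We use the intersection theory of \cite{F,Vi}.

\section{Lagrangian cycles}\label{sec:lag}

\subsection{Smooth varieties}
For a smooth variety $A$, let $\Lag(A)$ be spanned by the closed irreducible Lagrangian subvarieties of $T^*A$. If $A$ is smooth over a curve $B$, a \emph{family} is a combination of closed irreducible subvarieties of $T^*(A/B)$ that dominate $B$ and have Lagrangian general fibres. A family is determined by its fibre cycles $\Lambda_b$. All of these are Lagrangian, by the following lemma.

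\begin{lemma}\label{lem:iso}
Let $Y$ be an irreducible variety dominating $B$. Let $\beta$ be a relative $2$-form that vanishes on a dense open set. Then $\beta$ restricts generically to zero on every subvariety $Y'$ of a fibre. In particular, subvarieties of isotropic varieties are isotropic.
\end{lemma}

\begin{proof}
After blowing up $Y'$, normalizing and shrinking, we may assume that $Y$ is smooth and $Y'$ is a divisor. In analytic coordinates at a general point, $Y'=\{z=0\}$ and the map to $B$ is $z^m$. A lift of $\beta$ to an absolute form satisfies $\beta\wedge dz=0$, so it restricts to zero on $Y'$. For the last claim take $Y=Y_0\times B$.
\end{proof}

The characteristic cycle is the isomorphism from $\CF(A)$ onto the conic cycles given by $\CC(\Eu_\Sigma)=(-1)^{\dim\Sigma}[T^*_\Sigma A]$, where $\Eu$ is the Euler obstruction. We use four operations.

\emph{Translation.} For a regular function $u$, the cycle $\Lambda-du$ is the translate of $\Lambda$ by $-du$.

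\emph{Local multiplicity.} The rescaled cycles $s^{-1}\Lambda$, for $s\neq0$, extend to a family over $\A^1$. Its fibre at $0$ is conic, and we define $\nu_\Lambda$ by
\[
\CC(\nu_\Lambda)=\lim_{s\to0}s^{-1}\Lambda .
\]
For prime $\Lambda$ the limit is the normal cone of $\Lambda\cap\zeta$ in $\Lambda$. So at an isolated point of $\Lambda\cap\zeta$, the value of $\nu_\Lambda$ is the intersection multiplicity. Clearly $\nu_{\CC(f)}=f$.

\emph{Smooth pullback.} For $g:A'\to A$ smooth of relative dimension $d$, put $g^*\Lambda=(-1)^d[\Lambda\times_AA']$. This commutes with $\CC$, with $\nu$, with translation and with taking fibres of families.

\emph{Proper pushforward.} For a proper map $h:Y\to A$ of smooth varieties or smooth DM stacks, put
\[
h_*\Lambda=\mathrm{pr}_*(dh)^!\Lambda,\qquad T^*Y\xleftarrow{\ dh\ }Y\times_AT^*A\xrightarrow{\ \mathrm{pr}\ }T^*A .
\]
This is a class of dimension $\dim A$ on $\mathrm{pr}(dh^{-1}|\Lambda|)$. The two symplectic forms agree on the middle space, so this set is isotropic by Lemma \ref{lem:iso}. Hence $h_*\Lambda$ is a well-defined Lagrangian cycle. For the same reason $h\times\mathrm{id}_B$ takes families to families. By the standard properties of refined Gysin maps \cite[Chapter 6]{F}, $h_*$ is functorial. It also commutes with smooth base change, scaling, translation by $du$ for $u$ on $A$, and taking fibres of families.

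\subsection{Singular schemes and stacks}
Let $U$ be an affine scheme, closed in a smooth affine $A$. Let $\Lag(U)\subset\Lag(A)$ consist of the cycles lying over $U$.

A Lagrangian contained in a coisotropic subvariety is a union of characteristic leaves. So a prime Lagrangian whose image in $A$ has closure $\Sigma$ is, over $\Sigma^{\rm sm}$, the preimage of a prime Lagrangian $L\subset T^*\Sigma^{\rm sm}$ dominating $\Sigma$. Thus $\Lag(U)$ has a basis of pairs $(\Sigma,L)$, and it does not depend on $A$. The same description applies to families, using relative cotangent bundles.

The maps $\CC$ and $\nu$, translation, and fibres of families are unchanged when $A$ is embedded in a larger smooth variety. Any two embeddings of $U$ extend to a common one, so these operations are intrinsic. A smooth map $U'\to U$ is locally the base change of a smooth map $A'\to A$, which defines smooth pullback.

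Cycles satisfy smooth descent. For a stack $X$ we therefore define $\Lag(X)$, and families on $X\to B$, as compatible systems on smooth affine charts. For a proper morphism $h$ of DM type between smooth stacks, $h_*$ is defined on charts of the target.

\begin{lemma}\label{lem:push}
For such $h$ we have $\CC(h_*f)=h_*\CC(f)$ and $\nu_{h_*\Lambda}=h_*\nu_\Lambda$.
\end{lemma}

\begin{proof}
For proper maps of smooth varieties the first formula is classical; see \cite[Proposition 9.4.2]{KS} and \cite{Gi}. In general we may assume that the target is affine, so that the source $Y$ is a separated DM stack. Chow's lemma, resolution of singularities and induction on dimension give the following fact.
\begin{itemize}
\item[$(*)$] For any separated DM stack $Y$, the group $\CF(Y)$ is spanned by the functions $k_*1$, where $k:Y'\to Y$ is proper and $Y'$ is a smooth quasi-projective variety.
\end{itemize}
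The classical case applies to $hk$, and \'etale locally to $k$. Hence $h_*\CC(k_*1)=(hk)_*\CC(1)=\CC(h_*k_*1)$. The second formula follows because $h_*$ commutes with scaling and with fibres of families.
\end{proof}

\begin{lemma}\label{lem:detect}
Let $U'\to U$ be an \'etale map of affine schemes, let $O\subset U'$ be open, and let $\Lambda\in\Lag(U')$. If $\nu_{\Lambda-du}$ vanishes on $O$ for all $u\in\cO(U)$, then $\Lambda$ vanishes over $O$.
\end{lemma}

\begin{proof}
Locally $U'\to U$ is the base change of an \'etale map $A'\to\A^n$. Suppose $(a,\xi)$ is a smooth point of $|\Lambda|$ with $a\in O$. Choose a quadratic polynomial $u$ such that the graph of $du$ meets $|\Lambda|$ transversally at $(a,\xi)$. Then $\nu_{\Lambda-du}(a)$ is the multiplicity of $\Lambda$ at that point, which is nonzero.
\end{proof}

\section{Deligne--Mumford stacks without an embedding}\label{sec:DM}

In this section $X$ is a separated DM stack and $\cF$ is a coherent sheaf on $X$. A \emph{presentation} is a surjection $E\to\cF|_U$ from a vector bundle on an \'etale chart $U$.

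A \emph{prime $d$-cycle on $\cF$} is a pair $(\Sigma,L)$ as follows. First, $\Sigma\subset X$ is an integral closed substack. Choose a modification $\widetilde\Sigma\to\Sigma$ on which $\cF$ modulo torsion becomes a vector bundle $Q$. Then $L\subset Q$ is an integral closed substack of dimension $d+\operatorname{rk}Q$ dominating $\widetilde\Sigma$. Different modifications are compared by strict transform. Put
\[
0^!(\Sigma,L)=(\widetilde\Sigma\to X)_*\,0_Q^![L]\in A_d(X).
\]

A cycle $\alpha$ on $\cF$ gives a cycle $\alpha_E$ on each presentation: take the preimage of $L$ over a dense open subset of $\Sigma$, and then its closure. These cycles are compatible with \'etale restriction and with pullback along surjections $E'\to E$ over $\cF$.

Conversely, every compatible system $(\alpha_E)$ comes from a unique $\alpha$. Indeed, let $e_0$ be a section of $\ker(E\to\cF)$. Comparing the surjections $E\oplus\cO\to E$ given by $(\mathrm{id},0)$ and $(\mathrm{id},e_0)$ shows that $\alpha_E$ is invariant under translation by $\C e_0$. So each component generically descends to $\cF|_\Sigma$. The results agree because any two presentations are locally dominated by their direct sum.

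\begin{lemma}\label{lem:gysin}
\leavevmode
\begin{enumerate}
\item If $E\to\cF$ is a global presentation, then $0^!\alpha=0^!_E\alpha_E$.
\item Let $k:Y\to X$ be proper, let $\alpha$ be a $(d+n)$-cycle on $k^*\cF$, and let $\gamma$ be a Chern class of degree $n\geq0$ on $Y$. Suppose the images of $|\alpha_{k^*E}|$ in the presentations $E$ have dimension at most $d+\operatorname{rk}E$. Then the cycles $k_*(\gamma\cap\alpha_{k^*E})$ define a $d$-cycle $k_*(\gamma\cap\alpha)$ on $\cF$, and $0^!k_*(\gamma\cap\alpha)=k_*(\gamma\cap0^!\alpha)$.
\item Suppose $X$ maps to a curve $B$ and all components of $\alpha$ dominate $B$. Then the fibres of the $\alpha_E$ define a cycle $\alpha_b$ on $\cF|_{X_b}$, and $0^!\alpha_b$ is the fibre of $0^!\alpha$ at $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The map $E|_{\widetilde\Sigma}\to Q$ is surjective, and the preimage of $L$ maps birationally onto $\alpha_E$.

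(2) Let $\alpha=(\Sigma',L')$ and $\Sigma=k(\Sigma')$. Choose $\widetilde\Sigma'$ mapping to $\widetilde\Sigma$. Then $Q'$ is the pullback of $Q$. Let $L\subset Q$ be the image of $L'$. Let $m$ be the degree of $\gamma$ on the generic fibre of $L'\to L$, or $m=0$ if $\dim L<d+\operatorname{rk}Q$. The pushforward of $\gamma\cap[L']$ to $Q$ is $m[L]$. The generic fibre is the same in a presentation, so $k_*(\gamma\cap\alpha_{k^*E})=m(\Sigma,L)_E$. The claim follows because $0_Q^!$ commutes with proper pushforward and Chern classes.

(3) The fibres form a compatible system. By Chow's lemma there is a projective surjection $k:Y\to X$ with $Y$ quasi-projective. We can write $\alpha=k_*\alpha'$: pull each component back to a subvariety of $Y$ that is generically finite over $\Sigma$, and divide by the degree. On $Y$ there is a global presentation. So (1) and (2) reduce the claim to the commutativity of Gysin maps.
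\end{proof}

A Lagrangian cycle $(\Sigma,L)$ defines a $0$-cycle on $\Omega_X$, by taking the preimage of $L$ under $\Omega_X|_\Sigma\to\Omega_\Sigma$ generically. On the presentation $T^*A|_U$ this is the Lagrangian cycle itself. We obtain
\[
0^!:\Lag(X)\to A_0(X).
\]
Likewise a family over $B$ is a $1$-cycle on $\Omega_{X/B}$. Lemma \ref{lem:gysin}(3), applied to the family $s^{-1}\Lambda$ on $X\times\A^1$, gives
\begin{equation}\label{eq:conic}
0^!\Lambda=0^!\CC(\nu_\Lambda).
\end{equation}

\begin{proposition}\label{prop:DM}
For every proper morphism $h:X\to X'$ of separated DM stacks, $h_*0^!\CC(f)=0^!\CC(h_*f)$. In particular, if $X$ is proper, then $\deg0^!\Lambda=\int_X\nu_\Lambda/|G_x|\,d\chi$.
\end{proposition}

\begin{proof}
Let $k:Y\to X$ be proper, with $Y$ a smooth quasi-projective variety of dimension $n$. We show that
\begin{equation}\label{eq:GB}
0^!\CC(k_*1)=k_*(c_n(T_Y)\cap[Y]).
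\end{equation}
The first claim then follows from $(*)$, by applying \eqref{eq:GB} to $k$ and $hk$. The second follows from \eqref{eq:conic}, taking $X'$ to be a point.

Let $q:\mathbb P(\Omega_Y\oplus\cO)\to Y$ be the bundle of lines, with universal quotient $\xi$. For a presentation $E$ of $k^*\Omega_X$, the map $E\to k^*\Omega_X\to\Omega_Y$ is a section of $\Omega_Y$ over the total space of $E$. Let $K\subset E$ be its zero scheme, and let $C\subset K\times_Y\Omega_Y$ be the normal cone of $K$. The cycles $[\mathbb P(C\oplus1)]$ on $q^*E$ are compatible with flat pullback. They therefore define an $n$-cycle $\alpha$ on $q^*k^*\Omega_X$. By \cite[Proposition 3.3 and \S14.1]{F}, the class $q_*(c_n(\xi)\cap\alpha_{q^*E})$ is the localized top Chern class of the section.

First take $E$ to be the pullback of $T^*A|_U$, for an embedded chart $U\subset A$ of $X$. The localized class is then $(dk)^![\zeta_Y]$, and the image of $K$ in $T^*A$ is isotropic. So Lemma \ref{lem:gysin}(2) applies to $kq$, and Lemma \ref{lem:push} gives
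\[
(kq)_*(c_n(\xi)\cap\alpha)=(-1)^n\CC(k_*1).
\]
Next take $E$ to be a global presentation on $Y$. Lemma \ref{lem:gysin}(1) gives
\[
q_*(c_n(\xi)\cap0^!\alpha)=0_E^!(c_n(\Omega_Y)\cap[E])=c_n(\Omega_Y)\cap[Y].
\]
Now \eqref{eq:GB} follows from Lemma \ref{lem:gysin}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}(1)]
The obstruction sheaf is $\Omega_X$. The obstruction cones in its presentations \cite[Proposition 2.2]{Be} form a compatible system, hence a $0$-cycle $\alpha$ on $\Omega_X$. For an affine \'etale chart $U\subset A$, Behrend proved that the obstruction cone in $T^*A$ has cycle $\CC(\nu_U)$ \cite[Corollary 4.15]{Be}. Thus $\alpha=\CC(\nu_X)$.

Let $\mathfrak E$ be the vector bundle stack of the obstruction theory. Locally $\mathfrak E=[E_1/E_0]$, where $E_1$ is a presentation of the obstruction sheaf. So every cycle $\beta$ on that sheaf defines a cycle $\beta_{\mathfrak E}$ on $\mathfrak E$, compatibly with proper pushforward. The cycle $\alpha_{\mathfrak E}$ is that of the intrinsic normal cone.

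Write $\alpha=k_*\alpha'$ as in the proof of Lemma \ref{lem:gysin}(3). On the quasi-projective scheme $Y$, the stack $k^*\mathfrak E$ is globally of the form $[E_1/E_0]$. Hence $0^!_{k^*\mathfrak E}\alpha'_{k^*\mathfrak E}=0^!\alpha'$ by Lemma \ref{lem:gysin}(1). The Gysin map of a vector bundle stack commutes with projective pushforward \cite{Kr}. Therefore $[X]^{\rm vir}=k_*0^!\alpha'=0^!\alpha$. Proposition \ref{prop:DM} gives the degree.
\end{proof}

\section{Balanced weights}\label{sec:weights}

\subsection{Valuations on cones}
Let $T$ be a torus and $\ft=X_*(T)\otimes\R$. Let $\cP(T)$ be the $\Q$-span of the indicator functions of closed rational polyhedral cones in $\ft$. We identify sets with their indicator functions. Let $\cL(T)\subset\cP(T)$ be spanned by the functions that are invariant under translation by some rational line. A \emph{balanced valuation} is a linear map $\rho:\cP(T)\to\Q$ with
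\[
\rho(\cL(T))=0,\qquad\rho(\{0\})=1 .
\]

Call $\theta\in\ft^*$ \emph{irrational} if it is nonzero on every nonzero cocharacter. For such $\theta$, put
\[
\rho_\theta(C)=\chi_c(C\cap\{\theta\ge0\}).
\]
This is a balanced valuation, because $\chi_c([0,\infty))=0$. We will use the fact that a closed polyhedral cone has $\chi_c=0$ unless it is a linear subspace.

An \emph{arrangement} $\cH$ means a finite set of rational hyperplanes in $\ft$ with intersection $\{0\}$. Its relatively open cells span a subspace $\cP(\cH)\subset\cP(T)$. For a cell $\sigma$,
\begin{equation}\label{eq:rho}
\rho_\theta(\sigma)=\begin{cases}(-1)^{\dim\sigma}&\text{if $\theta>0$ on all extreme rays of $\overline\sigma$},\\0&\text{otherwise.}\end{cases}
\end{equation}
For a cocharacter $\lambda$, put $(s_\lambda\varphi)(y)=\lim_{t\to+\infty}\varphi(y+t\lambda)$. This operator preserves $\cP(T)$ and each $\cP(\cH)$.

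\begin{lemma}\label{lem:val}
\leavevmode
\begin{enumerate}
\item If a subspace $\cQ\subset\cP(T)$ is stable under all $s_\lambda$, then $\cQ\cap\cL(T)=\sum_{\lambda\ne0}s_\lambda\cQ$.
\item On $\cP(\cH)$, every balanced valuation is a $\Q$-linear combination of the $\rho_\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The function $s_\lambda\varphi$ is invariant under $\R\lambda$. Conversely, let $\varphi=\sum_{i=1}^m\varphi_i$, with $\varphi_i$ invariant under $\R\lambda_i$. Each $s_\lambda$ preserves invariance under any given line. So $(1-s_{\lambda_m})\cdots(1-s_{\lambda_1})$ kills every $\varphi_i$, and hence kills $\varphi$. Expanding the product gives the claim.

(2) Polarity $C\mapsto C^\circ=\{\theta:\theta|_C\le0\}$ extends to a linear map $D$ on the span of closed cones, with $D^2=\mathrm{id}$ \cite[Theorem IV.1.5]{Ba}. If $C\cap\{\theta\ge0\}$ is a linear subspace, then $\theta\in C^\circ$. That subspace is then a rational face of $C$ killed by $\theta$, so it is $\{0\}$. It follows that $\rho_\theta(\varphi)=(D\varphi)(\theta)$ for all $\varphi$.

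Suppose that all $\rho_\theta$ kill $\varphi$. Then $D\varphi$ is a combination of rational cones of dimension less than $\dim\ft$. Their polars contain rational lines, so $\varphi\in\cL(T)$. Thus a balanced valuation vanishes on the common kernel of the $\rho_\theta$. Since $\cP(\cH)$ has finite dimension, the claim follows.
\end{proof}

\subsection{The weight on a representation}
Let a torus $S$ act on a variety $Y$, and let $f$ be an invariant constructible function. Put
\[
\chi_S(Y,f)=\int_{\{\text{orbits }Sy\text{ with }S_y\text{ finite}\}}\frac{f(y)}{|S_y|}\,d\chi,\qquad\chi_S(Y)=\chi_S(Y,1).
\]

Let $G$ be a reductive group, possibly disconnected, with maximal torus $T$ and Weyl group $W=N_G(T)/T$. Let $V$ be a representation. For a cocharacter $\lambda$, let $V_\lambda$ be the sum of the weight spaces on which $\lambda\ge0$. Let $P_\lambda$ be the group of $g\in G$ for which $\lim_{t\to0}\lambda(t)g\lambda(t)^{-1}$ exists. Put
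\[
F_\lambda=G\times^{P_\lambda}V_\lambda\to V,\qquad F_{\lambda,x}=\{gP_\lambda:g^{-1}x\in V_\lambda\}.
\]
The fibre $F_{\lambda,x}$ is the variety of filtrations of $x$ of type $\lambda$.

Fix a $W$-invariant arrangement $\cH$ that contains the kernels of all roots and nonzero weights, and in which the fixed space of each element of $W$ is a union of cells. The objects above, and the number $|W\lambda|$, depend only on the cell $\sigma$ containing $\lambda$. So they make sense for real $\lambda$, and we also index them by $\sigma$.

For $x\in V$, let $T_x$ be a maximal torus of $G_x$. The number $\chi(G_x/T_x)$ is the order of the Weyl group of the reductive quotient of $G_x$, so it is positive. For a $W$-invariant balanced valuation $\rho$, define
\begin{equation}\label{eq:w}
a_x(\lambda)=\frac{\chi_{T_x}(F_{\lambda,x})}{|W\lambda|\,\chi(G_x/T_x)},\qquad w_\rho(x)=\rho(a_x).
\end{equation}

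Now let $p:X\to M$ be a good moduli space. A \emph{quotient chart} consists of a closed $G$-invariant subscheme $Z\subset V$, an \'etale map $Z\git G\to M$, and an isomorphism $[Z/G]\cong X\times_MZ\git G$ over $Z\git G$. By \cite[Theorem 4.12]{AHR}, every closed point $y\in X$ has a quotient chart \emph{centred} at it, meaning that $G=G_y$ and $0\in Z$ maps to $y$.

\begin{definition}\label{def:weight}
A function $w$ on the points of $X$ is a \emph{balanced weight} if $M$ is covered by quotient charts on each of which $w=w_\rho|_Z$ for some $W$-invariant balanced valuation $\rho$.
\end{definition}

Adding a trivial summand to $V$ does not change \eqref{eq:w}. Hence balanced weights pull back under base change $M'\to M$. If $x$ is a closed point with finite stabilizer, then $F_{\lambda,x}$ is empty for $\lambda\ne0$, and so $w(x)=1/|G_x|$.

\subsection{Reduction to the torus}
Let $H=TN$ be a Borel subgroup of $G^0$, with unipotent radical $N$. Let $\supp v$ be the set of weights occurring in a vector $v$, and put $\supp n=\supp(\log n)$ for $n\in N$. For any balanced valuation $\rho$, define a $T$-invariant constructible function on $N\times V$ by
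\[
\kappa_\rho(n,v)=\rho\{\lambda:\ \lambda<0\text{ on }\supp n,\ \ \lambda\ge0\text{ on }\supp v\}.
\]
Equivalently,
\begin{equation}\label{eq:kappa}
\kappa_\rho=\sum_\sigma\rho(\sigma)\,1_{N_\sigma\times V_\sigma},\qquad N_\sigma=\{n:\sigma<0\text{ on }\supp n\}.
\end{equation}
The cone defining $\kappa_\rho(n,v)$ is invariant under translation by every cocharacter that fixes $(n,v)$. Therefore
\begin{equation}\label{eq:free}
\kappa_\rho\text{ vanishes at all points with infinite $T$-stabilizer.}
\end{equation}
Let $e:N\times V\to V$ be the map $(n,v)\mapsto nv$.

\begin{lemma}\label{lem:orbit}
Let $K=H$, or let $K=G$ and assume that $\rho$ is $W$-invariant. Let $x\in V$ be such that $T$ contains a maximal torus $T_x$ of $K_x$. Then
\[
\frac{\chi_T(e^{-1}(Kx),\kappa_\rho)}{\chi(K/T)}=\frac{\chi_{T_x}(e^{-1}(x),\kappa_\rho)}{\chi(K_x/T_x)} .
\]
For $K=G$, both sides equal $w_\rho(x)$.
\end{lemma}

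\begin{proof}
The variety $N_\sigma\times V_\sigma\cong H\times^{H\cap P_\sigma}V_\sigma$ is an $H$-variety over $V$. The Bruhat decomposition stratifies $F_\sigma$ by the varieties $N_{\sigma'}\times V_{\sigma'}$ with $\sigma'\in W\sigma$. So for $W$-invariant $\rho$, we have
\begin{equation}\label{eq:bruhat}
[N\times V,\kappa_\rho]=\sum_{\sigma\bmod W}\rho(\sigma)[F_\sigma]
\end{equation}
in the rational Grothendieck group of $T$-varieties over $V$. This identifies the right side with $w_\rho(x)$ when $K=G$. In both cases, $[N\times V,\kappa_\rho]$ is a combination of $K$-varieties over $V$.

For a $K$-variety $F$ over $V$ we have $F\times_V(K/T_x)=K\times^{T_x}F_x$. Dividing by $T$ gives
\[
\chi_T\big(F\times_V(K/T_x)\big)=\chi_{T_x}\big((T\backslash K)\times F_x\big).
\]
Both sides are defined and additive on all $T$-varieties over $V$. So they agree on $[N\times V,\kappa_\rho]$. By \eqref{eq:free} only points with finite stabilizer occur in this class. The Euler characteristics of the fibres, namely $K_x/T_x$ on the left and $T\backslash K$ on the right, therefore factor out. This gives the formula.
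\end{proof}

Every orbit contains a point $x$ as in the lemma. So $w_\rho$ is a fibre integral of a constructible function, and it is constructible.

\section{Proof of Theorem \ref{A}}

Fix an affine space $A$, and let $Y,Y'$ be smooth stacks with maps to $A$. Call a linear map $\Phi:\CF(Y)\to\CF(Y')$ \emph{microlocal} if there is a linear map $\widetilde\Phi:\Lag(Y)\to\Lag(Y')$ with these properties:
\begin{itemize}
\item $\nu_{\widetilde\Phi\Lambda}=\Phi\nu_\Lambda$;
\item $\widetilde\Phi$ commutes with translation by $du$ for all $u\in\cO(A)$;
\item if $(\Lambda_b)$ is a family on $Y\times B$, then $(\widetilde\Phi\Lambda_b)$ is a family on $Y'\times B$.
\end{itemize}
By \S\ref{sec:lag}, smooth pullbacks and proper pushforwards of DM type over $A$ are microlocal. Linear combinations and composites of microlocal maps are microlocal.

\begin{lemma}\label{lem:hyp}
Let $K$ be a linear algebraic group with a central subgroup $\Gm$, and put $K'=K/\Gm$. Let $V=V_+\oplus V_0\oplus V_-$ be a representation of $K$, split by the sign of the $\Gm$-weights, with an invariant map $\pi:V\to A$. Then
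\[
\Delta f(v)=\chi_{\Gm}\big(V_+,f(v+\cdot)\big)-\chi_{\Gm}\big(V_-,f(v+\cdot)\big)
\]
is a microlocal map $\CF([V/K])\to\CF([V_0/K'])$. If $K$ has a character that is nontrivial on $\Gm$, then $f\mapsto f|_{V_0}$ is microlocal too.
\end{lemma}

\begin{proof}
Embed $(V_+\oplus V_-)\git\Gm$ in a representation $R$ of $K'$, sending the vertex to $0$. Together with $\pi$, this embeds $V\git\Gm$ equivariantly in $R'=V_0\times R\times A$. It also embeds $V_0$ in $R'$, by $v\mapsto(v,0,\pi(v))$.

Let $V^\pm\subset V$ be the open set where the $V_\pm$-component is nonzero. The maps $h^\pm:[V^\pm/K]\to[R'/K']$ are proper and of DM type, because over $R'$ they are the two GIT quotient stacks $[V^\pm/\Gm]$. They coincide over $R'\setminus V_0$. Their fibres over $v\in V_0$ are $[(v+(V_\pm\setminus0))/\Gm]$.

Restrict to $V^\pm$ and apply $h^+_*-h^-_*$. This gives functions and cycles lying over $V_0$, and on functions it is $\Delta$. So $\Delta$ is microlocal.

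For the last claim, choose a character of weight $k>0$ on $\Gm$. Add it to $V$ and pull $f$ back. This changes $\Delta f$ to $\Delta f+\frac1kf|_{V_0}$.
\end{proof}

\begin{proposition}\label{prop:key}
Let $G,V,\rho$ be as in \eqref{eq:w}. Let $\pi:V\to A$ be an invariant map such that $V\git G\to A$ is finite. Then
\[
I_\rho f(a)=\int_{[\pi^{-1}(a)/G]}f\,w_\rho\,d\chi
\]
is a microlocal map $\CF([V/G])\to\CF(A)$.
\end{proposition}

\begin{proof}
For any balanced valuation $\rho$ and any $f\in\CF([V/H])$, put
\[
J_\rho f(a)=\chi_T\big(N\times\pi^{-1}(a),\ \kappa_\rho(n,v)f(v)\big).
\]
By Lemma \ref{lem:orbit}, $I_\rho$ is the smooth pullback to $[V/H]$ followed by $|W|^{-1}J_\rho$. By Lemma \ref{lem:val}(2), it suffices to show that $J_\theta:=J_{\rho_\theta}$ is microlocal for every irrational $\theta$. Write $\kappa_\theta=\kappa_{\rho_\theta}$. We may assume that $G$ is connected. We use induction on $\dim T$. If $T$ is trivial, then $J_\theta=\pi_*$ with $\pi$ finite.

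By \eqref{eq:rho}, $J_\theta$ depends only on the chamber of $\theta$ in the complement of the walls $\lambda^\perp$, where $\lambda$ runs over the rays of $\cH$. We treat one chamber and then cross walls.

\smallskip
\emph{Step 1: a dominant chamber.} Take a chamber that contains a strictly dominant integral weight, and let $\theta$ now denote this weight. On cells, $\rho_\theta$ is still given by $\chi_c(\sigma\cap\{\theta\geq0\})$. Let $v_\theta$ be a highest weight vector of weight $\theta$, so that $G/H=G\cdot[v_\theta]$.

Call $x\in V$ semistable if $(x,[v_\theta])\in V\times G/H$ is GIT semistable for $\cO(1)$. By the Hilbert--Mumford criterion, $x$ is unstable if and only if there are $g$ and $\lambda$ with
\begin{equation}\label{eq:HM}
g^{-1}x\in V_\lambda,\qquad\lambda>0\text{ on }\supp(g^{-1}v_\theta).
\end{equation}
It is stable if and only if the same conditions, with a weak inequality, force $\lambda=0$. By the Bruhat decomposition it suffices to test $g\in N$, and then $\supp(g^{-1}v_\theta)=\{\theta\}$.

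Let $x$ be semistable and $n\in N$. Then $\theta\le0$ on the cone $\{\lambda:n^{-1}x\in V_\lambda\}$. This cone is generated by rays of $\cH$, so $\theta<0$ on it away from $0$. Hence $x$ is stable. Thus
\[
Y=[V^{ss}/H]=[(V\times G/H)^{ss}/G]
\]
is a smooth DM stack, proper over $V\git G$ and so over $A$. Moreover, $\kappa_\theta(n,n^{-1}x)$ is $1$ for $n=1$ and $0$ otherwise. By Lemma \ref{lem:orbit} with $K=H$, the orbit $Hx$ contributes $f(x)/|H_x|$ to $J_\theta f$.

We claim that unstable orbits contribute $0$. Let $x\in V$, let $v\in Gv_\theta$, and let $S\subset T$ be a subtorus that fixes $x$ and the line $\C v$. On $G/P_\sigma$ consider the $S$-invariant constructible function
\[
r_\sigma(g)=\chi_c\{\lambda\in\sigma:\ \lambda\ge0\text{ on }\supp g^{-1}x\cup\supp g^{-1}v\}.
\]
Decomposing each $G/P_\sigma$ into $N$-orbits gives
\begin{equation}\label{eq:building}
\sum_{\sigma\bmod W}\chi_S(G/P_\sigma,r_\sigma)=\chi_S(N,r),
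\end{equation}
where
\[
r(n)=\chi_c\{\lambda:\ \lambda<0\text{ on }\supp n,\ \ \lambda\ge0\text{ on }\supp n^{-1}x\cup\supp n^{-1}v\}.
\]
Take $v=v_\theta$ and $S=T_x$, a maximal torus of $H_x$. Then the right side of \eqref{eq:building} is $\chi_{T_x}(e^{-1}(x),\kappa_\theta)$. By Lemma \ref{lem:orbit}, we must show that it vanishes. The left side is unchanged if we replace $(x,v,S)$ by $(g^{-1}x,g^{-1}v,g^{-1}Sg)$.

Let $x$ be unstable, and choose a dominant $\lambda_0$ for which \eqref{eq:HM} has a solution $g$. The solutions form a nonempty closed $T_x$-stable subset of $G/H$. By Borel's fixed point theorem there is a solution with $g^{-1}T_xg\subset T$. Make the replacement above with this $g$. Since $N\subset P_{\lambda_0}$, for every $n\in N$ we now have
\[
\lambda_0\ge0\text{ on }\supp n\cup\supp n^{-1}x,\qquad\lambda_0>0\text{ on }\supp n^{-1}v .
\]
In the definition of $r(n)$, write each condition $1_{\{\alpha<0\}}$ as $1-1_{\{\alpha\ge0\}}$ and expand. We get a combination of closed cones, each containing $\lambda_0$ but not $-\lambda_0$. These all have $\chi_c=0$. So $r=0$, which proves the claim.

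Thus $J_\theta$ is restriction to $Y$ followed by proper pushforward to $A$, and it is microlocal.

\smallskip
\emph{Step 2: crossing a wall.} Let $\lambda$ be the primitive generator of a ray of $\cH$. Let $\theta_\pm$ lie in chambers adjacent along $\lambda^\perp$, with $\pm\theta_\pm(\lambda)>0$. In their common facet choose $\theta_0$ that is irrational for $T'=T/\lambda(\Gm)$.

Identify $N$ with its Lie algebra $\fn$. Split $\fn$ and $V$ by the sign of the $\lambda$-weights, with subscripts $+,0,-$ as in Lemma \ref{lem:hyp}. The group $G'=Z_G(\lambda)/\lambda(\Gm)$ acts on $V_0$, and $V_0\git G'\to V\git G$ is finite by Luna's theorem \cite{Lu}. Let $\kappa'_{\theta_0}$ and $J'_{\theta_0}$ be the function and the operator attached to $(G',V_0)$. By induction, $J'_{\theta_0}$ is microlocal.

The hyperplanes of $\cH$ that contain $\lambda$ form an arrangement in $\ft/\R\lambda$. Each of its cells $\tau$ corresponds to one cell $\tau^+$ of $\cH$ having $\lambda$ as an extreme ray, and to one cell $\tau^-$ having $-\lambda$ as an extreme ray. By \eqref{eq:rho}, $\rho_{\theta_+}-\rho_{\theta_-}$ takes the value $\mp\rho_{\theta_0}(\tau)$ on $\tau^\pm$, and it vanishes on all other cells. Also
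\[
\fn_{\tau^\pm}\times V_{\tau^\pm}=\big((\fn_0)_\tau\times(V_0)_\tau\big)\times(\fn_\mp\times V_\pm).
\]
So \eqref{eq:kappa} gives
\[
\kappa_{\theta_-}-\kappa_{\theta_+}=\kappa'_{\theta_0}\boxtimes\big(1_{\fn_-\times V_+}-1_{\fn_+\times V_-}\big).
\]
By \eqref{eq:free}, the $T'$-stabilizers are finite wherever $\kappa'_{\theta_0}\neq0$. Hence we may compute $\chi_T$ by applying $\chi_{\Gm}$ to the second factor and then $\chi_{T'}$ to the first. For $v\in V_0$, the map $\pi$ is constant on $v+V_\pm$, and
\[
\chi_{\Gm}\big(\fn_\mp\times V_\pm,f(v+\cdot)\big)=\chi_{\Gm}\big(V_\pm,f(v+\cdot)\big)+\chi_{\Gm}(\fn_\mp)f(v).
\]
We conclude that
\[
J_{\theta_-}f-J_{\theta_+}f=J'_{\theta_0}\big(\Delta f+c\,f|_{V_0}\big),\qquad c=\chi_{\Gm}(\fn_-)-\chi_{\Gm}(\fn_+).
\]
The right side is microlocal, by pullback to $[V/Z_H(\lambda)]$ and Lemma \ref{lem:hyp} with $K=Z_H(\lambda)$. Any two chambers are joined by a sequence of such crossings, so every $J_\theta$ is microlocal.
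\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Uniqueness follows from Lemma \ref{lem:detect}.

For existence, take a quotient chart $Z\subset V$ on which $w=w_\rho$, and a closed embedding $V\git G\subset A$. A cycle $\Lambda\in\Lag(X)$ gives a cycle on $[V/G]$ lying over $Z$. By Proposition \ref{prop:key}, the cycle $\widetilde I_\rho\Lambda\in\Lag(A)$ satisfies \eqref{eq:char} for all $u\in\cO(A)$. By Lemma \ref{lem:detect} it lies over $Z\git G$.

Let $M'\to Z\git G$ be \'etale, with $M'$ affine. The base change of the chart is again a quotient chart with $w=w_\rho$. So there is a cycle on $M'$ satisfying \eqref{eq:char} for all $u\in\cO(M')$. By Lemma \ref{lem:detect}, it is unique and equals the pullback of $\widetilde I_\rho\Lambda$. Hence the local cycles agree on overlaps, and they glue to $p_*\Lambda$.

(1) Apply Proposition \ref{prop:DM} to $M$, and then \eqref{eq:char} with $u=0$. This gives
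\[
\deg0^!p_*\Lambda=\int_M\nu_{p_*\Lambda}\,d\chi=\int_X\nu_\Lambda w\,d\chi .
\]

(2) On a quotient chart, embed $Z$ in $V\times B$ by the graph of $Z\to B$. Then $(\Lambda_b)$ is a family on $[V/G]\times B$. So $(\widetilde I_\rho\Lambda_b)$ is a family on $A\times B$, and it lies over $Z\git G$. These families glue, because a family is determined by its fibres. Thus $(p_*\Lambda_b)$ is a family on $M\to B$, and Lemma \ref{lem:gysin}(3) applies.

(3) All points are closed and have finite stabilizer, so $w=1/|G_x|$ and $p^w_*=p_*$. By \eqref{eq:conic} and Proposition \ref{prop:DM}, we have $0^!p_*\Lambda=0^!\CC(p_*\nu_\Lambda)=p_*0^!\Lambda$. The last assertion is Lemma \ref{lem:gysin}(1).
\end{proof}

\section{Proof of Theorem \ref{B}}

We use the following facts from \cite[\S1]{HL}. For a torus $S$, the points of $\Map(BS,X)$ are pairs $(x,S\to G_x)$. Write $\Filt(X)=\Map([\A^1/\Gm],X)$. Both constructions commute with base change over $M$. For $X=[Z/G]$ they are
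\[
\coprod_{\phi:S\to G}[Z^\phi/Z_G(\phi)]\qquad\text{and}\qquad\coprod_{\lambda}[(F_\lambda\times_VZ)/G],
\]
where the unions run over conjugacy classes.

Consider a centred chart and a subtorus $S\subset T$. By Luna's theorem, $V^S\git Z_G(S)^0\to V\git G$ is a finite map of cones. So the connected components of $Z^S$ have closed images in $Z\git G$. Moreover, every point of $Z^S$ over the centre has $0$ in the closure of its $Z_G(S)^0$-orbit. This has two consequences.
\begin{itemize}
\item[(a)] For a closed point $y\in X$, the components of $\Filt(p^{-1}(p(y)))$ are indexed by the conjugacy classes of cocharacters of $G_y$.
\item[(b)] After shrinking a centred chart, for every $S\subset T$ all points of $Z^S$ lie in the same component of $\Map(BS,X)$ as $0$.
\end{itemize}
For (b), note that there are only finitely many distinct subschemes $Z^S$, and remove the images of their components that miss $0$.

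\begin{proof}[Proof of (1)]
A \emph{face} is a torus $S$ together with a component $\xi$ of $\Map(BS,X)$ on which $S\to G_x$ is injective.

The group of automorphisms of $S$ preserving $\xi$ is finite. To see this, represent a point of $\xi$ in a chart, with $S\subset T$. The translates of a cocharacter of $S$ under this group all give points of one component of $\Map(B\Gm,X)$. This component is quasi-compact, so the translates lie in finitely many $G$-conjugacy classes. Hence every cocharacter has a finite orbit, and the group is finite.

We construct balanced valuations $\rho_\xi$ on $\cP(S)$ for all faces, compatible with isomorphisms and with restriction to subtori. We use induction on $\dim S$, the case $\dim S=0$ being trivial.

Let $\cQ\subset\cP(S)$ consist of the functions supported on finitely many proper rational subspaces. The valuations already constructed glue to a functional on $\cQ$: evaluate each cell using the subtorus that it spans. If $\varphi$ is supported on a proper subspace, then $s_\lambda\varphi$ is either zero or a line-invariant function on that subspace. So the glued functional kills $\cQ\cap\cL(S)$, by Lemma \ref{lem:val}(1). Extend it to $\cP(S)/\cL(S)$, and average over the automorphism group of the face. Doing this once for each isomorphism class of faces completes the induction.

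Let $x\in X$, and let $y$ be the closed point of its fibre over $M$. Let $T'$ be a maximal torus of $G_y$, with Weyl group $W'$. By (a), the fibres $F'_{\lambda',x}$ over $x$ of the components of $\Filt(p^{-1}(p(y)))$ are indexed by $\lambda'\in X_*(T')/W'$. Formula \eqref{eq:w} therefore gives an intrinsic function $a'_x\in\cP(T')$. Define $w(x)=\rho_{\xi'}(a'_x)$, where $\xi'$ is the face through $(y,T')$.

Now take any centred chart $[Z/G]$ satisfying (b). Let $\rho$ be the valuation of the face through $(0,T)$; it is $W$-invariant. Suppose $x$ and $y$ lie in this chart, and conjugate so that $T'\subset T$. By (b), $\rho$ restricts to $\rho_{\xi'}$. Moreover, $F_{\lambda,x}$ is the disjoint union of the $F'_{\lambda',x}$ with $\lambda'\in(W\lambda\cap X_*(T'))/W'$. So $a_x$ and the extension of $a'_x$ by zero have the same sum over each $W$-orbit. Hence $w_\rho(x)=\rho(a_x)=\rho(a'_x)=w(x)$, and $w$ is balanced.

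Finally, for $[Y/GL_n]$ each component of $\Map(B\Gm,X)$ lies in some $[Y^\lambda/Z_{GL_n}(\lambda)]$, and for a DM stack $\Map(B\Gm,X)=X$.
\end{proof}

\begin{proof}[Proof of (2)]
Closed points of $\fM$ are polystable objects. Graded and filtered points of $\fM$ are graded and filtered objects whose graded pieces are semistable with the same phase, or the same reduced Hilbert polynomial \cite[\S7]{AHLH}. Let $\Fl_k(E)$ be the variety of such flags $0\subsetneq E_1\subsetneq\dots\subsetneq E_k=E$. With $G_E=\Aut(E)/\Gm$, put
\[
w^{\rm JS}(E)=\frac1{\chi(G_E/T_E)}\sum_{k\ge1}\frac{(-1)^{k-1}}k\,\chi_{T_E}(\Fl_k(E)).
\]

Take a centred chart satisfying (b). Then $G=(\prod GL_{d_i})/\Gm$ and $\ft=\R^d/\R$, where $d=\sum d_i$. The cells of the braid arrangement $\cH_0$ in $\ft$ are the ordered partitions of $\{1,\dots,d\}$. Let $k(\sigma)$ be the number of blocks of $\sigma$.

The set of weights of a graded object is locally constant in families. So by (b), the torus given by a splitting of an object of the chart into $k$ nonzero summands is conjugate to a block scalar torus with $k$ blocks. Applying this to associated graded objects shows that $F_{\lambda,E}$ depends only on the braid cell of $\lambda$. It also shows that $\Fl_k(E)$ is the disjoint union of the $F_{\sigma,E}$ over the $W$-orbits of braid cells with $k(\sigma)=k$.

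Define $\rho$ on $\cP(\cH_0)$ by $\rho(\sigma)=(-1)^{k(\sigma)-1}/k(\sigma)$. Then $\rho(\varphi)$ is the coefficient of $n$ in the polynomial
\[
\sum_{y\in\{1,\dots,n\}^d}\varphi(y)=\sum_\sigma\varphi(\sigma)\binom n{k(\sigma)} .
\]
For $\lambda\ne0$, the function $s_\lambda\varphi$ depends only on the order of the coordinates within each block of $\lambda$. Its polynomial is therefore a combination of products of at least two polynomials that vanish at $n=0$. So $\rho(s_\lambda\varphi)=0$. By Lemma \ref{lem:val}(1) and averaging, $\rho$ extends to a $W$-invariant balanced valuation. Then $w^{\rm JS}=w_\rho$ on the chart, so $w^{\rm JS}$ is balanced.

We recall the definition of the DT invariant in the form given in \cite[\S6]{Br}. Put $\epsilon=\sum_k\frac{(-1)^{k-1}}k[\Fl_k\to\fM]$ in the motivic Hall algebra. By Joyce's no-pole theorem \cite{Jo}, we have $(\mathbb L-1)\epsilon=\sum c_i(\mathbb L)[Y_i\to\fM]$, where the $Y_i$ are varieties and the $c_i$ are regular at $\mathbb L=1$. The invariant is $-\sum c_i(1)\int_{Y_i}\nu_\fM\,d\chi$.

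Since $\nu_\fM=-\nu_X$, Fubini's theorem rewrites the invariant as $\int_X\nu_Xw'\,d\chi$. Here $w'(E)$ is found by restricting $(\mathbb L-1)\epsilon$ to $B\Aut(E)$:
\[
w'(E)=\lim_{q\to1}\frac1{P_q(G_E)}\sum_k\frac{(-1)^{k-1}}kP_q(\Fl_k(E)),
\]
where $P_q$ is the virtual Poincar\'e polynomial, normalized so that $P_1=\chi$.

By \eqref{eq:free} and \eqref{eq:bruhat}, the flags with infinite $T_E$-stabilizer cancel in this sum. The stabilizer of a flag in a maximal torus of $\Aut(E)$ is the unit group of an algebra, so it is connected. Hence $T_E$ acts freely on the remaining flags. Torsors under tori are Zariski locally trivial, so we may divide numerator and denominator by $P_q(T_E)$. This gives $w'=w^{\rm JS}$.
\end{proof}

\section{Proof of Theorem \ref{C}(2) and Corollary \ref{D}}\label{sec:DT}

The cycles $\CC(\nu_{X_b})$ need not form a family. For example, the critical locus of $bx$ on $\A^1$ is empty unless $b=0$. We will connect these cycles to a family through Lagrangian cycles that are not conic.

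Let $\mathbf X$ be the derived stack and $\fM$ its truncation. A gerbe is locally trivial, so pullback identifies Lagrangian cycles and families on $X$ with those on $\fM$. We may therefore work with smooth affine charts $U\to\fM$. All differential forms and cotangent complexes are relative to $B$.

\subsection*{Step 1: local one-forms}
Embed $U$ in an affine scheme $A$ smooth over $B$, with ideal $I$. The symplectic form pulls back to a class in $H^1(F^2)$ of the Hodge-completed derived de Rham complex of $U/B$ \cite{PTVV}. There is a natural filtered comparison map from this complex to the $I$-adic completion of $\Omega_A^\bullet$, with the filtration $F^p=I^{p-\bullet}\Omega_A^\bullet$; see \cite[VIII.2]{Il} and \cite[\S4]{Bh}. On graded pieces it is induced by $L_U\to[I/I^2\to\Omega^1_A|_U]$. Projecting to $F^2/F^4$, we obtain
\[
\eta\in I\,\Omega_A^1\qquad\text{with}\qquad d\eta\in I^2\,\Omega_A^2 .
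\]
Modulo $d(I^2)+I^3\Omega^1_A$, this form is well defined and natural in the pair $(U,A)$.

Call $(U,A)$ \emph{critical} if the coefficients of $\eta$ generate $I$. Call it \emph{minimal} at $x\in U_b$ if $T_xU_b=T_xA_b$. Near $x$, any embedding can be cut down to a minimal one, using elements of $I$ with independent differentials.

An embedding that is minimal at $x$ is critical near $x$. Indeed, minimality gives $H^{-1}(L_U|_x)=I/\mathfrak m_xI$. Contraction with $\eta$ is then, up to sign, the composite
\[
T_xU_b\to H^0(T_{\mathbf X}|_x)\xrightarrow{\ \sim\ }H^{-1}(L_{\mathbf X}|_x)\to I/\mathfrak m_xI ,
\]
whose middle map is the symplectic form. The map $U\to\fM$ is smooth and $L_{\fM/\mathbf X}$ lies in degrees $\le-2$, so $H^{-1}(L_{U/\mathbf X}|_x)=0$. Hence the outer maps are surjective, and Nakayama's lemma applies.

\subsection*{Step 2: limit cycles}
Let $C\to B$ be a map from a curve, possibly constant, sending $c$ to $b$. Let $s$ be a nonzero function on $C$ that vanishes at $c$. For a critical pair $(U,A)$, let $\Lambda_{U,A}$ be the fibre cycle at $c$ of the closure of the graph of $\eta/s$ in $T^*(A_C/C)$.

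\begin{lemma}\label{lem:limit}
The cycles $(-1)^{\dim(U/X)}\Lambda_{U,A}$ glue to an element of $\Lag(X_b)$. If $C=\{b\}\times\A^1$ with coordinate $s$, this element is $\CC(\nu_{X_b})$.
\end{lemma}

\begin{proof}
Since the pair is critical, the closure of the graph is $\Spec\cO_{A_C}[I/s]$. Its fibre $D$ at $c$ is a closed subscheme of $\Spec\Sym(I/I^2)$ lying over $U_b$, and $D$ does not depend on $\eta$. The form $\eta$ gives a linear closed embedding of $\Spec\Sym(I/I^2)$ in $T^*(A/B)|_U$, and $\Lambda_{U,A}=\eta_*[D]$.

On the graph, the symplectic form equals $d\eta/s=s\beta$. Here $\beta=d\eta/s^2$ is regular on $\Spec\cO_{A_C}[I/s]$. Apply Lemma \ref{lem:iso} to the difference between the symplectic form and $s\beta$. It shows that $\Lambda_{U,A}$ is Lagrangian.

We make three comparisons.

(i) Changing $\eta$ by an element of $d(I^2)+I^3\Omega^1_A$ changes the embedding by a map with values in the span of $dI$. Let $D_j$ be a component of $D$ whose image in $U_b$ has closure $\Sigma$. Its two embedded copies are prime Lagrangians with the same image in $T^*\Sigma^{\rm sm}$, so they are equal. Hence $\Lambda_{U,A}$ does not depend on the representative $\eta$.

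(ii) Let $g:A'\to A$ be smooth of relative dimension $d$, and let $U'=g^{-1}U$. Then $(U',A')$ is critical, with form $g^*\eta$. Flat base change gives $\Lambda_{U',A'}=(-1)^dg^*\Lambda_{U,A}$.

(iii) Let $U\subset A_1\subset A$, with both embeddings critical. By (ii) we may work \'etale locally and assume that $A=A_1\times\A^k$. Then $D=D^1\times\A^k$, where $D^1$ is the scheme attached to $A_1$. Let $D^1_j$ be a component of $D^1$ whose image has closure $\Sigma$. The image of $\eta(D^1_j\times\A^k)$ in $T^*\Sigma^{\rm sm}$ contains the image of $\eta|_{A_1}(D^1_j)$. Both images are irreducible Lagrangians, so they are equal. The multiplicities also agree. Hence $\Lambda_{U,A}=\Lambda_{U,A_1}$ in $\Lag(U_b)$.

Let $A$ and $A'$ be two embeddings of $U$ that are minimal at $x$. A minimal embedding inside $A\times_BA'$ is \'etale over both near $x$. So (i)--(iii) show that $\Lambda_{U,A}$ depends only on $U$. By (ii), the signed cycles are compatible with smooth pullback, so they glue.

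If $C=\{b\}\times\A^1$, then $D$ is the normal cone of $U_b$ in $A_b$. Each component $D_j$ is embedded as a conic Lagrangian, hence as the conormal variety of its image $\Sigma_j$. Therefore
\[
\Lambda_{U,A}=\CC\Big(\sum_j(-1)^{\dim\Sigma_j}\operatorname{mult}(D_j)\Eu_{\Sigma_j}\Big)=\CC(\nu_{U_b}),
\]
by the definition of the Behrend function \cite[\S1]{Be}.
\end{proof}

\subsection*{Step 3: connecting the limits}
Cover $\fM$ by finitely many critical pairs. For each pair, the graph of $\eta/s$ is flat over $B\times(\A^1\setminus0)$, where $s$ is the coordinate on $\A^1$. By Raynaud--Gruson flattening \cite{RG}, there is a blow-up $R\to B\times\A^1$, with centre in $\{s=0\}$, over which the closures of all these graphs are flat. Since $B\times\A^1$ is a smooth surface, we may take $R$ to be a composite of point blow-ups. The reduced divisor $\{s=0\}\subset R$ then consists of a copy $\widetilde B$ of $B$ and finitely many trees of smooth rational curves.

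Let $z$ be a point of this divisor over $b$. Choose a curve $C\subset R$ through $z$ that is not contained in the divisor. By flatness, the restriction of each closure to $C$ is the closure considered in Step 2. So by Lemma \ref{lem:limit}, the signed fibre cycles at $z$ glue to a cycle $\Lambda_z\in\Lag(X_b)$. By flatness again, the $\Lambda_z$ form a family along each component of the divisor.

On an exceptional curve over $b$, this is a family on $X_b\times\mathbb P^1$. By Theorem \ref{A}(2), the classes $\Lambda_z\cdot\zeta$ are the fibres of a class in $A_1(M_b\times\mathbb P^1)$. They are therefore all equal in $A_0(M_b)$.

The fibre of $R$ over $(b,0)$ is connected, so $\Lambda_z\cdot\zeta$ is constant on it. This fibre contains the point $\tilde b\in\widetilde B$. It also meets the strict transform of $\{b\}\times\A^1$, at a point $z$ where $\Lambda_z=\CC(\nu_{X_b})$. Hence
\[
\CC(\nu_{X_b})\cdot\zeta=\Lambda_{\tilde b}\cdot\zeta .
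\]
By Theorem \ref{A}(2), applied to the family on $\widetilde B$, the right sides are the fibres of one class in $A_1(M)$. Theorem \ref{A}(1) computes their degrees. This proves Theorem \ref{C}(2). \qed

\begin{proof}[Proof of Corollary \ref{D}]
The claim is local on $B$, so we may assume that $B$ is affine and that the relative canonical bundle is trivial. The relative stack $\fM$ of semistable objects is of finite type and has a good moduli space that is proper over $B$ \cite[Theorem 21.24]{BLMNPS}. It is the truncation of an open substack of the derived stack of perfect complexes, which is $(-1)$-shifted symplectic over $B$ \cite[Theorems 2.5 and 2.12]{PTVV}. Apply Theorem \ref{C}(2) to the rigidification of $\fM$, with the weight $w^{\rm JS}$ of Theorem \ref{B}(2).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} M. Aguiar and S. Mahajan, \emph{Topics in hyperplane arrangements}, Amer. Math. Soc., 2017.

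\bibitem{AHR} J. Alper, J. Hall and D. Rydh, \emph{A Luna \'etale slice theorem for algebraic stacks}, Ann. of Math. 191 (2020).

\bibitem{AHLH} J. Alper, D. Halpern-Leistner and J. Heinloth, \emph{Existence of moduli spaces for algebraic stacks}, Invent. Math. 234 (2023).

\bibitem{Ba} A. Barvinok, \emph{A course in convexity}, Amer. Math. Soc., 2002.

\bibitem{BLMNPS} A. Bayer, M. Lahoz, E. Macr\`i, H. Nuer, A. Perry and P. Stellari, \emph{Stability conditions in families}, Publ. Math. IH\'ES 133 (2021).

\bibitem{Be} K. Behrend, \emph{Donaldson--Thomas type invariants via microlocal geometry}, Ann. of Math. 170 (2009).

\bibitem{Bh} B. Bhatt, \emph{Completions and derived de Rham cohomology}, arXiv:1207.6193.

\bibitem{Br} T. Bridgeland, \emph{Hall algebras and curve-counting invariants}, J. Amer. Math. Soc. 24 (2011).

\bibitem{BIK} C. Bu, A. Ib\'a\~nez N\'u\~nez and T. Kinjo, \emph{Intrinsic Donaldson--Thomas theory II. Stability measures and invariants}, arXiv:2502.20515.

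\bibitem{CL} H.-L. Chang and J. Li, \emph{Semi-perfect obstruction theory and Donaldson--Thomas invariants of derived objects}, Comm. Anal. Geom. 19 (2011).

\bibitem{F} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem{Gi} V. Ginsburg, \emph{Characteristic varieties and vanishing cycles}, Invent. Math. 84 (1986).

\bibitem{HL} D. Halpern-Leistner, \emph{On the structure of instability in moduli theory}, arXiv:1411.0627.

\bibitem{Il} L. Illusie, \emph{Complexe cotangent et d\'eformations II}, Lecture Notes in Math. 283, Springer, 1972.

\bibitem{Ji1} Y. Jiang, \emph{The Pro-Chern--Schwartz--MacPherson class for DM stacks}, Pure Appl. Math. Q. 11 (2015).

\bibitem{Ji2} Y. Jiang, \emph{Symmetric semi-perfect obstruction theory revisited}, arXiv:1811.08480.

\bibitem{Jo2} D. Joyce, \emph{Constructible functions on Artin stacks}, J. London Math. Soc. 74 (2006).

\bibitem{Jo} D. Joyce, \emph{Configurations in abelian categories III. Stability conditions and identities}, Adv. Math. 215 (2007).

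\bibitem{JS} D. Joyce and Y. Song, \emph{A theory of generalized Donaldson--Thomas invariants}, Mem. Amer. Math. Soc. 217 (2012).

\bibitem{K} M. Kashiwara, \emph{Index theorem for constructible sheaves}, Ast\'erisque 130 (1985).

\bibitem{KS} M. Kashiwara and P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem{KLS} Y.-H. Kiem, J. Li and M. Savvas, \emph{Generalized Donaldson--Thomas invariants via Kirwan blowups}, arXiv:1712.02544.

\bibitem{Kr} A. Kresch, \emph{Cycle groups for Artin stacks}, Invent. Math. 138 (1999).

\bibitem{Lu} D. Luna, \emph{Adh\'erences d'orbite et invariants}, Invent. Math. 29 (1975).

\bibitem{Mac} R. MacPherson, \emph{Chern classes for singular algebraic varieties}, Ann. of Math. 100 (1974).

\bibitem{MT} D. Maulik and D. Treumann, \emph{Constructible functions and Lagrangian cycles on orbifolds}, arXiv:1110.3866.

\bibitem{Oh} T. Ohmoto, \emph{A note on Chern--Schwartz--MacPherson class}, arXiv:1004.0011.

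\bibitem{PTVV} T. Pantev, B. To\"en, M. Vaqui\'e and G. Vezzosi, \emph{Shifted symplectic structures}, Publ. Math. IH\'ES 117 (2013).

\bibitem{PT} D. Piyaratne and Y. Toda, \emph{Moduli of Bridgeland semistable objects on 3-folds and Donaldson--Thomas invariants}, arXiv:1504.01177.

\bibitem{RG} M. Raynaud and L. Gruson, \emph{Crit\`eres de platitude et de projectivit\'e}, Invent. Math. 13 (1971).

\bibitem{Sa} M. Savvas, \emph{Intrinsic stabilizer reduction and generalized Donaldson--Thomas invariants}, arXiv:2005.13768.

\bibitem{Vi} A. Vistoli, \emph{Intersection theory on algebraic stacks and on their moduli spaces}, Invent. Math. 97 (1989).

\end{thebibliography}

\end{document}
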